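\documentclass[11pt,fleqn]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem*{Theorem}{Theorem}
\newtheorem*{Proposition}{Proposition}
\newtheorem*{Lemma}{Lemma}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{Definition}{Definition}
\theoremstyle{definition}
\newtheorem*{Example}{Example}
\newtheorem*{Remark}{Remark}

\newcommand\para[1]{\par\medskip\noindent\textbf{#1.}\ }
\newcommand\NN{\mathbb N}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\renewcommand\O{\mathcal O}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Alb{Alb}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Proj{Proj}

\title{Toric degeneration of K3 surfaces, Fano threefolds\\ and related varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

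\begin{abstract}
We prove that every smooth complex projective surface with numerically trivial
canonical class, and in particular every K3 surface, has a toric degeneration
with respect to every polarization. That is, its section ring can be filtered
so that the associated graded ring is an affine semigroup algebra. For
polarizations of negative canonical degree we give a necessary and sufficient
condition, which always holds when the irregularity is at most one. It follows
that every smooth surface of negative Kodaira dimension and every smooth Fano
threefold has a toric degeneration. The filtrations come from torsion points on
the curves of a linear system, which we find by means of the Betti map.
\end{abstract}

\section{Introduction}

A graded algebra has a toric degeneration if it carries a filtration whose
associated graded ring is the algebra of an affine semigroup. For the section
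ring of an ample line bundle $L$ on a projective variety $X$, such a filtration
produces a flat family over the affine line. Every fibre but one is $X$, and
the remaining fibre is a reduced and irreducible, possibly non-normal, toric
variety. Rigal and Zadunaisky \cite{RZ} show that, even for noncommutative
algebras, a toric degeneration amounts to a basis that multiplies like a
semigroup up to lower terms, and they use it to transfer homological
properties. Harada and Kaveh \cite{HK} use toric degenerations to construct
integrable systems.

The difficulty lies in finding the filtration. For Schubert varieties it is
supplied by the canonical basis, as Caldero discovered \cite{C}. The same
source serves for spherical varieties \cite{AB} and for quantum Schubert
varieties \cite{RZ}. When no large group is available one can turn to
valuations, following Anderson \cite{And}, but then one must prove that a value
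semigroup is finitely generated, and often it is not. Kaveh, Manon and Murata
\cite{KMM} single out as fundamental the question of whether a given polarized
variety has a toric degeneration. They show that one can always reach a variety
with a torus action of complexity one. They also settle the case of smooth
curves, where a toric degeneration exists exactly when a multiple of $L$ is
linearly equivalent to a multiple of a point. This always holds in genus at
most one, and fails for very general $L$ in higher genus.

In higher dimension the other positive results known to us concern special
situations. They include arithmetically Cohen--Macaulay varieties with a curve
section of genus at most one \cite{KMM}, rational varieties of complexity one
\cite{IM}, certain weak del Pezzo surfaces \cite{Mer}, and hypersurfaces of low
degree \cite{IL,LP}, among them the general quartic surface. Toric limits of
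Fano threefolds have been found family by family, in the weaker sense where the
nonzero fibres may vary; see for instance \cite{ILP}. A statement for all Mori
dream spaces was announced in \cite{PU}. We do not use it, and the later
article \cite{IL} treats the question as open already for hypersurfaces.

The purpose of this article is to prove a two-dimensional counterpart of the
result on curves. Let $(X,L)$ be a smooth polarized complex surface with
canonical class $K_X$. Theorem 4.6 says the following.
\begin{itemize}
\item If $X$ is a K3, Enriques, abelian or bielliptic surface, then $(X,L)$ has
a toric degeneration.
\item If $(K_X\cdot L)<0$, then $(X,L)$ has a toric degeneration if and only if
$c_1(L)^2$ agrees with a multiple of a point of $X$, up to torsion, in the
Albanese variety. This is automatic if the irregularity is at most one.
\item Every smooth projective surface of negative Kodaira dimension has a toric
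degeneration for a suitable polarization.
\end{itemize}
No genericity is assumed. We deduce in Theorem 4.7 that every smooth Fano
threefold has a toric degeneration in its anticanonical polarization, and so
does every smooth Fano variety of dimension $n$ and index at least $n-2$.

The starting point is a criterion of Anderson, K\"uronya and Lozovanu
\cite[Proposition 14]{AKL}. Take a smooth curve $C\in|mL|$ of genus $g$ and a
point $p\in C$. The semigroup of the flag $(C,p)$ is finitely generated when
$L|_C-(L\cdot C)p$ is a torsion point of the Jacobian of $C$. This imposes $g$
conditions, so on a fixed curve it usually fails. We let the curve move. For
large $m$ the pairs $(C,p)$ depend on
\[
  g+\chi(\O_X)-1-m(K_X\cdot L)
\]
parameters, so on K3, Enriques and many ruled surfaces there are enough of
them. To turn this count into a proof we use the Betti map, studied
systematically by Andr\'e, Corvaja and Zannier \cite{ACZ}, and the computation
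of its rank by Gao \cite{Gao}. The closest precedent we know is Voisin's use of
the Betti map to find torsion points of sections of Lagrangian fibrations
\cite{V2}. On abelian and bielliptic surfaces the count falls short by one, and
we recover the missing parameter by passing to a quotient.

All algebras in this article are commutative. We do not decide existence when
$(K_X\cdot L)>0$. We do show, for regular surfaces, that the flags above with
finitely generated semigroup then cease to be Zariski dense.
\\

The article is organized as follows.

Section 2 recalls how valuations give rise to the bases of \cite{RZ}, proves
the finite generation criterion in the form we need, and derives the necessary
condition in the Albanese variety.

Section 3 is about linear systems of curves on a surface. Its outcome is
Theorem 3.5, a numerical condition which guarantees a dense set of torsion
points.

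Section 4 checks this condition for each class of surfaces, and then passes to
higher dimension.

\section{Toric degenerations and isolating systems}

All varieties are complex, reduced and irreducible, and line bundles are
written additively. A \emph{polarized variety} $(X,L)$ is a projective variety
with an ample line bundle. Its section ring is
$R=\bigoplus_{k\ge0}H^0(X,kL)$.

\subsection*{Filtrations and valuations}

\para{2.1}
We use the commutative case of the definition in \cite[section 3]{RZ}.

\begin{Definition}
A \emph{toric degeneration} of $(X,L)$ is an exhaustive multiplicative
filtration $\CC=F_0R\subset F_1R\subset\cdots$ by finite dimensional graded
subspaces, such that $\gr R\cong\CC[\Gamma]$ for a finitely generated
semigroup $\Gamma\subset\NN^t$, the monomials being homogeneous.
\end{Definition}

Grade the Rees algebra $\mathcal R=\bigoplus_jF_jR\,t^j$ by the degree in $R$.
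Then $\mathcal X=\Proj\mathcal R$ is flat and projective over $\mathbb A^1$,
and it is isomorphic to $X\times\mathbb G_m$ away from the origin. Its fibre
$\mathcal X_0=\Proj\CC[\Gamma]$ is a variety containing a dense torus. So we
obtain a toric degeneration in the sense of \cite{KMM}. Restricting the
filtration to a Veronese subring gives a toric degeneration of $(X,kL)$ for
each $k>0$.

\para{2.2}
Let $n=\dim X$ and let $p$ be a smooth point of $X$. Fix a regular system of
parameters $z_1,\dots,z_n$ of $\O_{X,p}$ and a local generator $e$ of $L$. For
$0\neq f\in R_k$ let $v(f)\in\NN^n$ be the lexicographically smallest exponent
in the Taylor series of $f/e^k$. Set
\[
  \Gamma=\{(k,v(f))\mid k\ge0,\ 0\ne f\in R_k\},\qquad
  \Delta=\overline{\{a/k\mid (k,a)\in\Gamma,\ k>0\}}\subset\RR^n.
\]
These are the semigroup and the Newton--Okounkov body of the flag whose $i$-th
member is the component through $p$ of $z_1=\dots=z_i=0$. By
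\cite[Theorem A]{LM}, $\Delta$ is a compact convex set of volume $(L^n)/n!$.
The next lemma is due to Anderson \cite{And}; we recall how it fits the
framework of \cite{RZ}.

\begin{Lemma}
If $\Gamma$ is finitely generated then $(X,L)$ has a toric degeneration with
semigroup $\Gamma$.
\end{Lemma}
\begin{proof}
For each $s=(k,a)\in\Gamma$ choose $b_s\in R_k$ whose Taylor series has lowest
term $z^a$. These elements form a basis of $R$. The difference
$b_sb_{s'}-b_{s+s'}$ is a combination of basis elements of the same degree as
$b_{s+s'}$ and of larger value. Choose an integer $c$ with $a_i\le ck$ for all
$(k,a)\in\Gamma$ and all $i$. Order $\Gamma$ lexicographically through the
embedding $(k,a)\mapsto(k,ck-a_1,\dots,ck-a_n)$ in $\NN^{n+1}$. Then $\{b_s\}$
is a $(\Gamma,<)$-basis in the sense of \cite[section 3]{RZ}. It is proved
there that such a basis yields a filtration whose associated graded ring is a
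twisted semigroup algebra of $\Gamma$. In our case this ring is commutative.
Inverting its monomials then gives a Laurent polynomial ring, so the twist is
trivial.
\end{proof}

\subsection*{A criterion for finite generation}

\para{2.3}
The following is a variant of \cite[Proposition 14]{AKL}.

\begin{Definition}
An \emph{isolating system} on $(X,L)$ consists of sections $f_i\in R_{m_i}$,
with $1\le i\le n$ and $m_i>0$, whose only common zero is a smooth point $p$ of
$X$, and such that $f_1,\dots,f_{n-1}$ have linearly independent differentials
at $p$.
\end{Definition}

Replacing $f_n$ by a power gives another isolating system.

\begin{Proposition}
Given an isolating system, complete the functions $z_i=f_i/e^{m_i}$, $i<n$, to
a regular system of parameters at $p$. Then $\Gamma$ is finitely generated and
$\Delta$ is a simplex. In particular $(X,L)$ has a toric degeneration.
\end{Proposition}
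\begin{proof}
Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\ZZ^n$. Clearly
$v(f_i)=\epsilon_i$ for $i<n$. Also $v(f_n)=\mu\epsilon_n$, where $\mu$ is the
order of $f_n$ at $p$ along the smooth curve germ $z_1=\dots=z_{n-1}=0$. This
is the length of the scheme of common zeros of the $f_i$, so
$\mu=m_1\cdots m_n(L^n)$. Choose $f_0\in R_{m_0}$, with $m_0>0$, that does not
vanish at $p$. Then $v(f_0)=0$.

The points $v(f_i)/m_i$ for $0\le i\le n$ span a simplex inside $\Delta$ of
volume $\mu/(n!\,m_1\cdots m_n)=(L^n)/n!$. Hence this simplex equals $\Delta$.
Let $\Gamma'\subset\Gamma$ be generated by the elements $(m_i,v(f_i))$. We have
shown that $\Gamma$ lies in the semigroup $\overline\Gamma$ of lattice points
of the real cone spanned by $\Gamma'$. By Gordan's lemma
$\CC[\overline\Gamma]$ is a finite module over the noetherian ring
$\CC[\Gamma']$. So is its submodule $\CC[\Gamma]$, and therefore $\Gamma$ is
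finitely generated.
\end{proof}

\begin{Example}
On the Fermat surface $x^d+y^d+z^d+w^d=0$ take $f_1=z$ and $f_2=x-\zeta y$,
where $\zeta^d=-1$. This is an isolating system at $(\zeta:1:0:0)$. For $d=4$
we get a toric degeneration of one K3 surface. For a general K3 surface of
large genus there are no such evident sections, and we will have to find them
indirectly.
\end{Example}

\para{2.4}
Let $X$ be a smooth surface. A \emph{flag of level $m$} is a pair $(C,p)$,
where $C\in|mL|$ is a smooth curve and $p\in C$. We call it a \emph{torsion
flag} if $L|_C-(L\cdot C)p$ has finite order in $\Pic^0(C)$.

\begin{Corollary}
The semigroup of $(C,p)$ is finitely generated if and only if $(C,p)$ is a
torsion flag. In that case an equation $f_1$ of $C$ is part of an isolating
system $(f_1,f_2)$ at $p$.
\end{Corollary}
\begin{proof}
Put $d=(L\cdot C)$. For large $k$ the restriction
$H^0(X,kL)\to H^0(C,kL|_C)$ is surjective. If the flag is torsion, take $k$
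large and divisible, and lift a section with divisor $kdp$ to $f_2$. Then
$(f_1,f_2)$ is an isolating system and Proposition 2.3 applies.

Conversely, if $\Gamma$ is finitely generated then so is its face formed by the
elements $(k,0,j)$. These elements record the orders $j$ at $p$ of the nonzero
restrictions to $C$ of sections of $kL$. We have $j\le kd$, and by
Riemann--Roch the supremum of $j/k$ is $d$. It is attained at a generator of
the face, so some multiple $kL|_C$ has a section with divisor $kdp$.
\end{proof}

\subsection*{A necessary condition}

\para{2.5}
Let $(X,L)$ be a smooth polarized surface, and fix an Albanese map
$a:X\to\Alb(X)$. It extends additively to zero-cycles and factors through
rational equivalence. We say that $p\in X$ is \emph{balanced} if
\[
  a\bigl(c_1(L)^2-(L^2)\,p\bigr)
\]
is a torsion point. Write $q(X)=\dim\Alb(X)$. If $q(X)=0$ then every point is
balanced. If $q(X)=1$ then $a$ is surjective, so there is a balanced point. The
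following adapts the obstruction found for curves in \cite{KMM}.

\begin{Proposition}
If $(X,L)$ has a toric degeneration then $X$ has a balanced point.
\end{Proposition}
\begin{proof}
Keep the notation of 2.1. Let $W\subset\mathcal X$ be the open set where the
family is smooth. It contains $X\times\mathbb G_m$ and the dense torus
$T\subset\mathcal X_0$. A rational map from a smooth variety to an abelian
variety is a morphism, so $a$ induces a morphism $\alpha:W\to\Alb(X)$. Its
image lies in the closed set $a(X)$, and it is constant on the rational variety
$T$. Hence $\alpha(T)=\{a(p)\}$ for some $p\in X$.

Take $k$ such that $\mathcal R_k$ generates the $k$-th Veronese subring of
$\mathcal R$ over $\CC[t]$. By Bertini's theorem there are two elements of
$\mathcal R_k$ whose common zeros on $\mathcal X_0$ are $k^2(L^2)$ reduced
points of $T$. Over a neighbourhood of $0\in\mathbb A^1$ their common zero
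scheme is finite, \'etale and contained in $W$. The sum of the values of
$\alpha$ on its fibre over $t$ is continuous in $t$. This sum is
$k^2a(c_1(L)^2)$ for $t\neq0$, and it is $k^2(L^2)\,a(p)$ for $t=0$. Thus $p$
is balanced.
\end{proof}

\section{Torsion points in linear systems of curves}

In this section we give a numerical condition under which a linear system
contains many curves with a torsion point of the kind required in 2.4.

\subsection*{The Betti map}

\para{3.1}
Let $S$ be a smooth quasi-projective variety and $\mathcal A\to S$ a polarized
abelian scheme of relative dimension $\gamma\ge1$. After passing to a finite
\'etale cover of $S$ we may add a level structure. We then have a modular map
$\iota:\mathcal A\to\mathfrak A$ to the universal abelian variety, which
identifies each fibre of $\mathcal A$ with a fibre of $\mathfrak A$. We say
that $\mathcal A$ is \emph{geometrically simple} if its geometric generic fibre
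is a simple abelian variety.

Let $\xi$ be a section of $\mathcal A$. Over a small ball $\Omega\subset S$,
the coordinates of $\xi$ in a basis of the period lattice define a real
analytic map $\beta:\Omega\to(\RR/\ZZ)^{2\gamma}$, the \emph{Betti map}. The
point $\xi(s)$ is torsion exactly when $\beta(s)$ is rational. We use the
following special cases of theorems of Gao and of Gao and Habegger. The second
is needed only for Theorem 4.2(b).

\begin{Theorem}
Suppose that $\mathcal A$ is geometrically simple and that $\xi$ is not a
torsion section. Let $S_{\rm tor}$ be the set of $s\in S$ such that $\xi(s)$ is
a torsion point.
\begin{enumerate}[label=(\alph*)]
\item If $\dim\iota(\xi(S))\ge\gamma$, then $S_{\rm tor}$ is dense in $S$ for
the complex topology.
\item If $\dim S<\gamma$, then $S_{\rm tor}$ is not Zariski dense in $S$.
\end{enumerate}
\end{Theorem}
\begin{proof}
The hypotheses imply that the multiples of $\xi(S)$ are Zariski dense in
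$\mathcal A$. In this situation \cite[Theorem 1.1]{Gao} states that the generic
rank of $\beta$ is less than $2\gamma$ if and only if there is an abelian
subscheme $\mathcal B$, of relative dimension $\gamma'$, such that the image of
$\xi(S)$ under the modular map of $\mathcal A/\mathcal B$ has dimension less
than $\gamma-\gamma'$. The only candidates are $\mathcal B=\mathcal A$, for
which the inequality is false, and $\mathcal B=0$, which the hypothesis of (a)
excludes. So $\beta$ is a submersion on a dense open subset of each ball
$\Omega$. A submersion is open, so the preimage of the rational points is
dense. This proves (a).

By \cite[Theorem 1.1]{GH}, a subvariety of $\mathcal A$ with Zariski dense
multiples and Zariski dense torsion points has dimension at least $\gamma$.
This gives (b).
\end{proof}

\subsection*{Curves on a surface}

\para{3.2}
For the rest of this section we fix the following data:
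\begin{itemize}
\item a smooth projective surface $Y$, with $q=q(Y)$;
\item a very ample line bundle $M$ whose smooth members have genus $g\ge2$;
\item a closed subvariety $D\subset Y$ of dimension one or two;
\item a line bundle $\Lambda$ such that $d=(\Lambda\cdot M)$ is not zero.
\end{itemize}
Let $U\subset|M|$ be the open set of smooth curves, and put
\[
  Z=\{(C,p)\in U\times D\mid p\in C\},\qquad
  \nu(C,p)=\Lambda|_C-dp\in\Pic^0(C).
\]
The set $Z$ is open in a projective bundle over $D$. So it is irreducible, of
dimension $\dim|M|+\dim D-1$. It maps onto $U$ because $M$ is ample.

For $C\in U$ the map $H_1(C,\ZZ)\to H_1(Y,\ZZ)$ is surjective by the Lefschetz
hyperplane theorem. Hence the kernel $P_C$ of $\Pic^0(C)=\Alb(C)\to\Alb(Y)$ is
an abelian variety of dimension $g-q$. These kernels form an abelian scheme
$\mathcal P\to U$, polarized by the theta divisor. The image of $\nu(C,p)$ in
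$\Alb(Y)$ is $a(c_1(\Lambda)c_1(M)-dp)$, which does not depend on $C$.

\para{3.3}
The first hypothesis of Theorem 3.1 follows from Lefschetz theory.

\begin{Lemma}
Suppose $g>q$, and let $S\to U$ be a dominant morphism from a smooth variety.
Then the pull-back of $\mathcal P$ to $S$ is geometrically simple.
\end{Lemma}
\begin{proof}
Let $V=H_1(P_C,\QQ)$ be the vanishing homology of $C$. The monodromy group of
$U$ on $V$ is generated by Picard--Lefschetz transvections, and it acts
irreducibly \cite[chapter 3]{V1}.

An abelian subvariety of the geometric generic fibre spreads out to an abelian
subscheme over some smooth variety $S'$ dominating $S$. The image of
$\pi_1(S')$ in $\pi_1(U)$ has finite index. So we obtain a subspace
$V'\subset V$ that is stable under a subgroup of finite index of the monodromy
group. For each transvection $\theta$, some positive power
$\theta^k=1+k(\theta-1)$ preserves $V'$, and hence so does $\theta$. By
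irreducibility $V'$ is $0$ or $V$.
\end{proof}

\para{3.4}
Next we bound the size of the families along which $P_C$ is constant.

\begin{Lemma}
Suppose that $h^0(T_Y|_C)\le h$ for all $C\in U$. Let $F\subset U$ be a locally
closed subvariety such that the abelian varieties $P_C$, for $C\in F$, are all
isomorphic. Then $\dim F\le h$.
\end{Lemma}
\begin{proof}
The Jacobian of $C$ is isogenous to $P_C\times\Alb(Y)$. So the Jacobians of the
curves in $F$ lie in a single isogeny class, and this class contains only
countably many principally polarized abelian varieties. By Torelli's theorem
the image of $F$ in the moduli space of curves is countable. Since $F$ is
irreducible, the image is a point.

The family of curves over $F$ therefore becomes trivial on a nonempty \'etale
open set of $F$, and its Kodaira--Spencer map vanishes at a general point $C$.
That is, the tangent space $T_CF\subset H^0(N_{C/Y})$ lies in the kernel of the
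connecting map $H^0(N_{C/Y})\to H^1(T_C)$. This kernel is a quotient of
$H^0(T_Y|_C)$.
\end{proof}

\para{3.5}
We can now prove the existence result on which the next section rests.

\begin{Theorem}
In the setting of 3.2, assume the following.
\begin{enumerate}[label=(\roman*)]
\item The point $a(c_1(\Lambda)c_1(M)-dp)$ is torsion for every $p\in D$.
\item There is an integer $h$ such that $h^0(T_Y|_C)\le h$ for all $C\in U$,
and
\[
  \dim|M|+\dim D-1-h\ \ge\ g-q.
\]
\end{enumerate}
Then the pairs $(C,p)$ for which $\nu(C,p)$ is torsion are dense in $Z$ for the
complex topology.
\end{Theorem}
\begin{proof}
The point in (i) defines a morphism $D\to\Alb(Y)$ with countable image, so it
is constant. Let $N$ be its order. Then $\xi=N\nu$ is a section of the
pull-back of $\mathcal P$ to $Z$. If $g=q$, or more generally if $\xi$ is a
torsion section, there is nothing to prove. Otherwise let $S$ be a connected
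finite \'etale cover of the smooth locus of $Z$ over which the modular map
$\iota$ exists, and set $\phi=\iota\circ\xi:S\to\mathfrak A$. By Lemma 3.3 and
Theorem 3.1(a), it is enough to show that $\dim\phi(S)\ge g-q$.

Let $G$ be an irreducible component of a fibre of $\phi$. The abelian varieties
$P_C$ are all isomorphic along $G$, so by Lemma 3.4 the image of $G$ in $U$ has
dimension at most $h$. We claim that $G\to U$ has finite fibres. Fix $C\in U$.
There are finitely many isomorphisms of polarized abelian varieties between
$P_C$ and the fibre of $\mathfrak A$ containing the point $\phi(G)$. So $\xi$
takes finitely many values in $P_C$ at the points of $G$ above $C$. The map
$p\mapsto N(\Lambda|_C-dp)$ has finite fibres, being the composite of an
Abel--Jacobi embedding, multiplication by $-Nd\neq0$ and a translation. This
proves the claim.

Hence $\dim G\le h$, and by (ii) we get $\dim\phi(S)\ge\dim Z-h\ge g-q$.
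\end{proof}

\section{Toric degeneration of surfaces and Fano varieties}

We now apply Theorem 3.5 with three choices of $D$: the whole surface, the
exceptional curve of a blow-up, and one of the sixteen exceptional curves of a
Kummer surface.

\subsection*{Regular surfaces and ruled surfaces}

\para{4.1}
Let $(X,L)$ be a smooth polarized surface, and let $m$ be large. Then $mL$ is
very ample and has no higher cohomology, and its smooth members have genus
$g\ge2$. Riemann--Roch and adjunction give
\begin{equation}
  \dim|mL|-g=\chi(\O_X)-2-m(K_X\cdot L).
\end{equation}
By Serre duality and Serre vanishing, $H^0$ and $H^1$ of $T_X(-mL)$ are zero.
Therefore
\begin{equation}
  h^0(T_X|_C)=h^0(T_X)\qquad\text{for all }C\in|mL|.
\end{equation}

\para{4.2}
For regular surfaces the abundance of torsion flags is governed by the sign of
$(K_X\cdot L)$.

\begin{Theorem}
Let $(X,L)$ be a smooth polarized surface with $q(X)=0$. The following hold for
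all large $m$.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $(K_X\cdot L)<0$, or that $(K_X\cdot L)=0$ and
$H^0(T_X)=0$. Then torsion flags are dense among the flags of level $m$, for
the complex topology. This applies to all K3 and Enriques surfaces.
\item Suppose that $(K_X\cdot L)>0$. Then the flags of level $m$ with finitely
generated semigroup are not Zariski dense.
\end{enumerate}
\end{Theorem}
\begin{proof}
In 3.2 take $Y=D=X$, $M=mL$ and $\Lambda=L$. Then $Z$ is the variety of flags
of level $m$, and by (1)
\[
  \dim Z-g=\chi(\O_X)-1-m(K_X\cdot L).
\]
Condition (i) of Theorem 3.5 is empty, and by (2) we may take $h=h^0(T_X)$.
Since $q(X)=0$ we have $\chi(\O_X)\ge1$. So under either hypothesis of (a),
condition (ii) holds for large $m$. K3 and Enriques surfaces are regular, have
numerically trivial canonical class, and carry no nonzero vector fields.

In case (b) we have $\dim Z<g$ for large $m$. The section $\nu$ is not torsion,
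since it is not constant along any curve $C$. The result follows from Lemma
3.3, Theorem 3.1(b) and Corollary 2.4.
\end{proof}

Part (b) does not rule out toric degenerations, as the Fermat surfaces of 2.3
show.

\para{4.3}
When the canonical degree is negative there are so many parameters that the
point of the flag can be prescribed.

\begin{Proposition}
Let $(X,L)$ be a smooth polarized surface with $(K_X\cdot L)<0$, and let $p$ be
a balanced point. For all large $m$, the curves $C$ such that $(C,p)$ is a
torsion flag are dense among the smooth members of $|mL|$ through $p$. In
particular $C$ can be chosen transverse to any given tangent direction at $p$.
\end{Proposition}
\begin{proof}
Let $\sigma:Y\to X$ be the blow-up of $p$, with exceptional curve $E$. Take
$D=E$, $\Lambda=\sigma^*L$ and $M=m\Lambda-E$, which is very ample for large
$m$. The map $\sigma$ identifies the smooth members of $|M|$ with the smooth
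members of $|mL|$ through $p$. Each of them meets $E$ in exactly one point.
Thus $Z$ is the set of these curves, and $\nu=L|_C-(L\cdot C)p$.

The image of $\nu$ in $\Alb(Y)=\Alb(X)$ is $m\,a(c_1(L)^2-(L^2)p)$, so
condition (i) holds. The map $T_Y|_C\to\sigma^*T_X|_C$ is an isomorphism away
from $E$, hence injective. By (2) we may take $h=h^0(T_X)$. As
$\dim|M|=\dim|mL|-1$, formula (1) gives
\[
  \dim|M|-h-(g-q)=\chi(\O_X)-3-h^0(T_X)+q-m(K_X\cdot L),
\]
which is positive for large $m$. So Theorem 3.5 applies. Being transverse to a
given direction is a nonempty open condition on $C$, whence the last assertion.
\end{proof}

\subsection*{Abelian and bielliptic surfaces}

On these surfaces $\chi(\O_X)=0$, and the direct count of parameters falls
short by one. In both cases we work instead on a quotient, at a point over
which the quotient map is totally ramified.

\para{4.4}
We begin with abelian surfaces.

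\begin{Proposition}
Let $(A,L)$ be a polarized abelian surface. For all large $m$ there is a
torsion flag of level $2m$.
\end{Proposition}
\begin{proof}
After a translation we may assume that $L$ is symmetric. The involution $-1$
then acts trivially on the fibres of $2L$ at its sixteen fixed points, so $2L$
descends to an ample line bundle on $A/\pm1$.

Let $\sigma:\tilde A\to A$ be the blow-up of the fixed points, with exceptional
divisor $\tilde E$. Let $\pi:\tilde A\to Y$ be the quotient by the involution.
The surface $Y$ is the Kummer K3 surface, that is, the minimal resolution of
$A/\pm1$. The double cover $\pi$ is branched along the sixteen exceptional
curves $E_0,\dots,E_{15}$, where $E_0$ lies over the origin. Write
$\pi_*\O_{\tilde A}=\O_Y\oplus\O_Y(-\delta)$. Then $\pi^*\delta=\tilde E$ and
$(\delta\cdot E_i)=-1$.

Let $\Lambda$ be the pull-back to $Y$ of the descended bundle, so that
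$\pi^*\Lambda=2\sigma^*L$. Put $M=m\Lambda-\delta$ and $D=E_0$. Near a fixed
point, two linear coordinates $x,y$ on $A$ are anti-invariant generators of
$\O(-\tilde E)$. So they generate $\O_Y(-\delta)$, and $(x:y)$ embeds $Y$
locally in $(A/\pm1)\times\PP^1$. Thus $-\delta$ is very ample relative to
$A/\pm1$, and $M$ is very ample for large $m$.

A smooth curve $C'\in|M|$ meets each $E_i$ transversally in one point. Its
preimage $\tilde C=\pi^{-1}(C')$ is a smooth member of $|2m\sigma^*L-\tilde E|$,
and $\sigma$ maps it isomorphically onto a smooth curve $C\in|2mL|$ through the
origin.

We claim that $H^0(T_Y|_{C'})=0$. First consider the exact sequence
\[
  0\to\O_{\tilde A}(\tilde E-\tilde C)\to\O_{\tilde A}(\tilde E)
  \to\O_{\tilde C}(\tilde E)\to0.
\]
Since $K_{\tilde A}=\tilde E$, the group $H^1$ of the first term is dual to
$H^1(\O_{\tilde A}(\tilde C))$. This equals $H^1(A,\mathcal I(2mL))$, where
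$\mathcal I$ is the ideal of the sixteen points, and so it vanishes for large
$m$. As $H^0(\O_{\tilde A}(\tilde E))=\CC$, we find that
$H^0(\O_{\tilde C}(\tilde E))$ consists of the constants.

Now $T_Y\cong\Omega_Y$, and there are equivariant inclusions
\[
  \pi^*\Omega_Y\subset\Omega_{\tilde A}\subset
  \sigma^*\Omega_A(\tilde E)=H^0(\Omega_A)\otimes\O_{\tilde A}(\tilde E).
\]
They are isomorphisms away from $\tilde E$, so they remain injective on
$\tilde C$. Hence $H^0(T_Y|_{C'})$ embeds in the invariant part of
$H^0(\Omega_A)\otimes H^0(\O_{\tilde C}(\tilde E))=H^0(\Omega_A)$. The
involution acts on this space by $-1$, and the claim follows.

On a K3 surface $q=0$, and $\dim|M|$ equals the genus of $C'$. So Theorem 3.5
applies with $h=0$. It gives a smooth curve $C'$ such that $\Lambda|_{C'}-dp'$
is torsion, where $p'=C'\cap E_0$. The preimage of $p'$ in $C$ is the origin
$o$, counted twice. Pulling back, we see that $2L|_C-2d\,o$ is torsion, so
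$(C,o)$ is a torsion flag.
\end{proof}

\para{4.5}
For bielliptic surfaces the quotient has negative canonical degree, and we use
the freedom given by Proposition 4.3.

\begin{Proposition}
A polarized bielliptic surface $(X,L)$ has isolating systems $(f_1,f_2)$ in
which $f_1$ has arbitrarily large degree.
\end{Proposition}
\begin{proof}
We have $X=(E\times F)/G$, where $E$ and $F$ are elliptic curves, and $G$ is a
finite group of translations of $E$ acting faithfully on $F$ with
$F/G\cong\PP^1$ \cite[chapter VI]{Bea}. The Albanese map is $X\to E/G$, and
$b_2(X)=2$.

The map $F\to\PP^1$ is ramified, so some $\gamma\in G$ of prime order $\ell$
has a fixed point on $F$. Since $G$ is abelian, $(x,y)\mapsto(x,\gamma y)$
induces an automorphism $\tau$ of $X$. Since $G$ acts freely on $E$, the fixed
locus of $\tau$ is the image $\Sigma$ of $E\times F^\gamma$. It is a smooth
curve, possibly disconnected, and it dominates $E/G$. So $\tau$ has order
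$\ell$, and $Y=X/\tau$ is a smooth surface. The quotient map $\rho:X\to Y$ is
totally ramified along $\Sigma$, and it maps $\Sigma$ isomorphically onto the
branch curve $B$.

The fibres of $X\to E/G$ and $X\to F/G$ span the N\'eron--Severi group over
$\QQ$, and $\Pic^0(X)$ is pulled back from $E/G$. Both maps factor through $Y$.
Hence $kL=\rho^*H$ for some $k>0$ and some line bundle $H$ on $Y$, which is
ample because $\rho$ is finite. The formula $K_X=\rho^*K_Y+(\ell-1)\Sigma$
gives
\[
  \ell\,(K_Y\cdot H)=-(\ell-1)(\Sigma\cdot kL)<0.
\]
The surface $Y$ is dominated by $X$ and dominates $E/G$, so $q(Y)=1$. The curve
$B$ dominates $E/G$, so it maps onto $\Alb(Y)$. Consequently $B$ contains a
point $y$ that is balanced for $H$.

By Proposition 4.3 and Corollary 2.4 there is an isolating system $(g_1,g_2)$
on $(Y,H)$ at $y$, such that $g_1$ has arbitrarily large degree and its zero
curve is transverse to $B$ at $y$. The fibre $\rho^{-1}(y)$ is a single point
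$p$, and this is the only common zero of $\rho^*g_1$ and $\rho^*g_2$. The
restriction of $\rho^*g_1$ to $\Sigma$ has a simple zero at $p$, so $\rho^*g_1$
has nonzero differential there. Thus $(\rho^*g_1,\rho^*g_2)$ is an isolating
system.
\end{proof}

\subsection*{The main theorems}

\para{4.6}
We collect the previous results.

\begin{Theorem}
Let $X$ be a smooth complex projective surface.
\begin{enumerate}[label=(\alph*)]
\item If $K_X$ is numerically trivial, then $(X,L)$ has a toric degeneration
for every ample line bundle $L$.
\item Let $L$ be ample with $(K_X\cdot L)<0$. Then $(X,L)$ has a toric
degeneration if and only if $X$ has a balanced point. This is always the case
when $q(X)\le1$.
\item If $X$ has negative Kodaira dimension, then $(X,L)$ has a toric
degeneration for some ample line bundle $L$.
\end{enumerate}
In each case the degeneration comes from an isolating system, whose two degrees
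can be taken arbitrarily large.
\end{Theorem}
\begin{proof}
A surface with numerically trivial canonical class is a K3, Enriques, abelian
or bielliptic surface \cite[chapter VIII]{Bea}. Isolating systems are provided
by Theorem 4.2(a) and Proposition 4.4, through Corollary 2.4, and by
Proposition 4.5. In each of them $f_1$ has arbitrarily large degree, and we may
replace $f_2$ by a power. Proposition 2.3 now proves (a). In the same way, (b)
follows from Propositions 4.3 and 2.5.

For (c), the case of $\PP^2$ is covered by (b). Otherwise there is a morphism
$\psi:X\to B$ onto a smooth curve whose general fibre $F$ is $\PP^1$, and
$\Alb(X)=\Pic^0(B)$. Since $(K_X\cdot F)=-2$, adding a large multiple of $F$ to
an ample line bundle gives an ample $L$ with $(K_X\cdot L)<0$. For
$\eta\in\Pic^0(B)$, replacing $L$ by $L+\psi^*\eta$ keeps its numerical class
and adds $2(L\cdot F)\eta$ to $a(c_1(L)^2)$. So we can choose $\eta$ to make
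any given point balanced, and then apply (b).
\end{proof}

\begin{Example}
Let $X=B\times\PP^1$ and $L=L_B\boxtimes\O(1)$, where $B$ is a curve of genus
at least two and $L_B$ has large degree. Then $(K_X\cdot L)<0$, and $c_1(L)^2$
pushes forward to $2L_B$ on $B$. So $(X,L)$ has a toric degeneration exactly
when a multiple of $L_B$ is a multiple of a point. This is the condition of
\cite{KMM} for the curve $(B,L_B)$.
\end{Example}

\para{4.7}
Isolating systems can be lifted from a surface section, which gives the
following result in higher dimension.

\begin{Theorem}
Let $(X,L)$ be a polarized variety of dimension $n\ge3$. Suppose that $n-2$
sections of positive multiples of $L$ have as their scheme of zeros a smooth
surface $S$. If $K_S$ is numerically trivial, or if $(K_S\cdot L)<0$ and
$q(S)\le1$, then $(X,L)$ has a toric degeneration.

In particular, $(X,-K_X)$ has a toric degeneration for every smooth Fano
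threefold, and for every smooth Fano variety of dimension $n$ and index at
least $n-2$.
\end{Theorem}
\begin{proof}
Let $f_1,\dots,f_{n-2}$ be the given sections. For large $k$ the restriction
$H^0(X,kL)\to H^0(S,kL|_S)$ is surjective. So by Theorem 4.6 there is an
isolating system on $(S,L|_S)$, at some point $p$, which lifts to sections
$f_{n-1},f_n$ on $X$. The ring $\O_{X,p}$ has dimension $n$, and its quotient
by the $n-2$ elements $f_1,\dots,f_{n-2}$ is regular of dimension two. Hence
$p$ is a smooth point of $X$, and $f_1,\dots,f_{n-1}$ have independent
differentials at $p$. The only common zero of $f_1,\dots,f_n$ is $p$, so
Proposition 2.3 applies.

Now let $X$ be a smooth Fano variety of dimension $n\ge3$ and index
$r\ge n-2$, and write $-K_X=rH$. The linear system $|H|$ contains a smooth
member. This is due to Shokurov for $n=3$ \cite{Sho}, to Mella for $r=n-2$
\cite{Mel}, and follows from the classification in \cite{Fuj} for larger $r$.
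If $n\ge4$, this member is a Fano variety of index $r-1$ with fundamental
divisor the restriction of $H$. Sections of $H$ on it lift to $X$ because
$H^1(\O_X)=0$. By induction, $n-2$ sections of $H$ cut out a smooth surface
$S$, and $-K_S=(r-n+2)H|_S$. So either $K_S=0$ or $S$ is a del Pezzo surface.
The first part gives a toric degeneration of $(X,H)$, and by 2.1 also one of
$(X,rH)$.
\end{proof}

\begin{Remark}
The special fibres obtained here cannot be expected to be normal. A flat family
preserves $\chi(\O)$, which is $1$ for a normal projective toric variety and
$2$ for a K3 surface. Our proof also gives no bound on the order of the torsion
point, and hence none on the degrees of the generators of $\Gamma$.
\end{Remark}

\end{document}
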